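\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\fm{{\mathfrak m}}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\title[Geometric dimension growth in several variables]{Geometric dimension growth over function fields of several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

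\begin{document}

\begin{abstract}
Let $X$ be a projective variety of dimension $m$ over $\CC(t_1,\ldots,t_r)$, and let $X(b)$ be the space of its rational points of degree less than $b$. For $r=1$, geometric dimension growth lowers the trivial exponent $m+1$ for $\dim X(b)$ by one.

We show that in $r$ variables the saving is $2^r-1$, unless $X$ contains a large linear space. More precisely, if $X$ has no linear subspace of codimension less than $2^{r+2}$, then for every $b$ the dimension of $X(b)$ is at most its value for a smooth quadric of dimension $m$. Quadrics are the only extremal varieties, and we determine the optimal bound in degree at least $3$ as well. No assumption is made on the singularities or the coefficients of $X$.

For the remaining varieties we obtain the best possible saving up to a factor $2$. We also prove an optimal bound in terms of the least degree of a rational curve on $X$, and we extend the exponents to all complex function fields.
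\end{abstract}
\maketitle

\section{Introduction}

The dimension growth conjecture predicts that an integral projective variety of dimension $m$ and degree at least $2$ over $\QQ$ has $O(B^{m+\eps})$ rational points of height at most $B$, uniformly in its coefficients. Thus it saves one power of $B$ over a linear space. The conjecture was established outside degree $3$ in work of Heath-Brown, Browning and Salberger \cite{HB,BHS,Sal}, and a recent preprint of Huang--Liu \cite{HL} treats degree $3$. Buggenhout--Hendel--Vermeulen \cite{BHV} proved a geometric counterpart over $\CC(t)$. There the points of degree less than $b$ form an algebraic family, whose dimension they bound by $mb$.

The same question makes sense over the function field of a base of any dimension. Put $K=\CC(t_1,\ldots,t_r)$, and for a projective variety $X\subset\PP^n_K$ define
\begin{equation}\tag{$\star$}
X(b)=\{(a_0:\ldots:a_n)\in X(K)\mid a_i\in\CC[t_1,\ldots,t_r],\ \deg a_i<b\}.
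\end{equation}
When $X$ is defined over $\CC$, this is the space of rational maps $\PP^r\dashrightarrow X$ of degree less than $b$. Each $a_i$ has
\[
N_b=\binom{b+r-1}{r}
\]
coefficients. We refer to $\limsup_b \dim X(b)/N_b$ as the \emph{exponent} of $X$. It is at most $m+1$, where $m=\dim X$.

Much less is known for $r\geq2$ than for $r=1$. Building on the use of the circle method by Browning--Vishe \cite{BV}, Browning--Yamagishi \cite{BY} and Mishra \cite{Mis} computed the dimension of the space of morphisms from $\PP^2$, respectively $\PP^r$, to a smooth complex hypersurface of sufficiently low degree. Those results do not cover arbitrary varieties, which are the subject of dimension growth.

The count behind the Tsen--Lang theorem \cite{Lang} suggests what to expect. One quadratic equation imposes $N_{2b-1}\sim 2^rN_b$ conditions on the coefficients of the $a_i$. A smooth complex quadric of dimension $m$ therefore has exponent at least $m+2-2^r$. We prove a converse: no variety has more points than this count gives, unless it contains a linear space whose codimension is bounded in terms of $r$ alone.

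\subsection{Main results}
Let $\ell(X)$ be the largest dimension of a linear subspace of $X_{\overline K}$, and let $s(X)=\dim X-\ell(X)$ be its codimension.

\begin{maintheorem}[Dimension growth]\label{thm:A}
Let $X\subset\PP^n_K$ be a projective variety of dimension $m$ with $s(X)\geq2^{r+2}$. Then for every $b\geq1$,
\[
\dim X(b)\leq (m+2)N_b-N_{2b-1}-1.
\]
In particular, $X$ has exponent at most $m+2-2^r$.
\end{maintheorem}

Smooth quadrics of dimension at least $2^{r+3}$ attain this bound for every $b$ (Example~\ref{ex:quadric}). The hypothesis has the right order of magnitude, since the conclusion fails for every complex variety which contains a line and has $s(X)<2^r-1$. Note that neither the hypothesis nor the bound involves $n$ or the degree of $X$.

The next result shows that quadrics are the only extremal varieties, by a margin of a full power.

\begin{maintheorem}[Degree at least three]\label{thm:B}
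In the situation of Theorem~\ref{thm:A}, suppose that $X$ is geometrically integral of degree at least $3$. Then for every $b\geq1$,
\[
\dim X(b)\leq (m+1)N_b-N_{2b-1}.
\]
In particular, $X$ has exponent at most $m+1-2^r$.
\end{maintheorem}

This bound is also attained for every $b$ (Example~\ref{ex:pencil}). To deal with small values of $s(X)$, put
\[
\gamma_r(s)=\sum_{i=1}^s(1-2^{-r})^i .
\]

\begin{maintheorem}[Arbitrary varieties]\label{thm:C}
Let $X\subset\PP^n_K$ be a projective variety of dimension $m$. Then as $b\to\infty$,
\[
\dim X(b)\leq\bigl(m+1-\gamma_r(s(X))+o(1)\bigr)N_b,
\]
where the error term depends only on $m$ and $r$.
\end{maintheorem}

Bernoulli's inequality gives $\gamma_r(s)\geq\frac12\min\{s,2^r-1\}$. On the other hand, no saving larger than $\min\{s,2^r-1\}$ can hold for all varieties with $s(X)=s$, by Example~\ref{ex:quadric}. So Theorem~\ref{thm:C} is within a factor $2$ of the optimal saving for all $r$ and $s$.

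If $X$ contains no lines, then the exponent is smaller by an exponential factor.

\begin{maintheorem}[Varieties without short rational curves]\label{thm:D}
Let $X\subset\PP^n_K$ be a projective variety of dimension $m$, and let $e\geq1$ be an integer such that $X_{\overline K}$ contains no rational curve of degree less than $e$. Then for every $b\geq1$,
\[
\dim X(b)\leq(m+1)N_{\lceil b/e\rceil}-1 .
\]
\end{maintheorem}

Equality holds for Veronese varieties. For a geometrically integral curve of degree $d$ we get the exponent $2/d^r$, which replaces the exponent $2/d$ of \cite{HB,BHV}. For $r=1$, Theorem~\ref{thm:D} is a form of Mori's bend-and-break \cite{Mori}, with the optimal constant found by Jovinelly--Lehmann--Riedl \cite{JLR}.

The rationality of $K$ plays no role in the exponents of the first three theorems.

\begin{maintheorem}[Arbitrary function fields]\label{thm:E}
Let $T$ be a smooth irreducible complex projective variety of dimension $r\geq 1$ with an ample divisor $H$, and put $W_b=H^0(T,\cO_T(bH))\subset\CC(T)$. Let $X\subset\PP^n$ be a projective variety over $\CC(T)$ satisfying the hypotheses of Theorem~\ref{thm:A}, \ref{thm:B} or~\ref{thm:C}, and let $\theta$ be the bound for the exponent given there. Then the solutions in $W_b^{n+1}$ of the equations of $X$ form a variety of dimension at most $(\theta+o(1))\dim W_b$.
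\end{maintheorem}

Uniform bounds for the number of points over $\QQ(t_1,\ldots,t_r)$ follow as well, see Corollary~\ref{cor:arith}.

\begin{remark}\label{rem:open}
It is natural to ask whether every geometrically integral $X$ has exponent at most
\[
\max\{\ell(X)+1,\ m+2-2^r\}.
\]
We prove this if $s(X)\geq2^{r+2}$ (Theorem~\ref{thm:A}), if $\ell(X)=0$ (Theorem~\ref{thm:D}), and if $s(X)\leq1$ (Proposition~\ref{prop:nonlinear}). We have not been able to prove it in general. In the remaining cases Theorem~\ref{thm:C} gives a weaker bound.
\end{remark}

To prove Theorems~\ref{thm:A} and~\ref{thm:B}, we degenerate a polynomial map into a configuration of points of $X$. The points are indexed by the vertices of a graph, and adjacent points must span a line in $X$. The graph has exactly $N_{2b-1}-N_b$ edges, so the task is to show that the edges impose independent conditions. We move one vertex at a time. If some vertex has little freedom, we delete it and use induction. If all vertices move freely, a dependence among the conditions yields two large subvarieties whose join lies in $X$, and Terracini's lemma then produces a large linear space.

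The degeneration is the usual one attached to a regular subdivision \cite{GKZ}, here the alcove triangulation \cite{KKMS}. Chains of lines are a standard tool for rational curves, see for instance \cite{HRS}, and Aizenbud--Avni \cite{AA} used degenerations to varieties attached to graphs in their study of representation varieties.

Theorem~\ref{thm:C} rests on a different observation. The coefficients of degree less than $b/2$ make up only a proportion $2^{-r}$ of all coefficients. Once they are fixed, the family degenerates into the intersection of a subvariety with one of its tangent spaces, and we can iterate.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} contains the two degenerations used throughout, the facts we need on linear spaces, and examples. In Section~\ref{sec:graphs} we bound configurations of lines. Section~\ref{sec:tangent} carries out the iteration of tangent sections. The main results are deduced in Section~\ref{sec:main}, which also contains the bend-and-break argument.

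\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions and notation}
Varieties are reduced, but need not be irreducible. We write $t^u=t_1^{u_1}\cdots t_r^{u_r}$ and $|u|=u_1+\ldots+u_r$. Put
\[
S_b=\{u\in\ZZ_{\geq0}^r:|u|<b\},
\]
so that $|S_b|=N_b$, and let $V_b$ be the span of the $t^u$ with $u\in S_b$.

For a finite-dimensional $\CC$-subspace $V\subset K$, let $\widehat X(V)\subset V^{n+1}$ be the set of common zeros of the homogeneous equations of $X$. It is Zariski closed. The tuples of degree exactly $\delta$ with no common factor form an open subset of $\widehat X(V_{\delta+1})$, as one sees by homogenizing. The set $X(b)$ is the disjoint union, over $\delta<b$, of the quotients of these open sets by $\CC^\times$. Hence it is constructible, and if it is non-empty then
\begin{equation}\label{eq:cone}
\dim X(b)\leq\dim\widehat X(V_b)-1.
\end{equation}

A \emph{cone} is a non-empty closed subset $Z$ of a complex vector space which is stable under scalar multiplication. We write $\lambda(Z)$ for the largest dimension of a vector subspace contained in $Z$.

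\begin{definition}
For a cone $Z\subset\CC^{n+1}$ and a finite set $S\subset\ZZ^r$, put
\[
Z[S]=\Bigl\{(x_u)_{u\in S}\in(\CC^{n+1})^S:\ \sum_{u\in S}x_ut^u\in Z\text{ for all }t\in(\CC^\times)^r\Bigr\}.
\]
\end{definition}

This is again a cone. Its dimension is monotone in $S$ and does not change when $S$ is translated.

We will take limits in the following sense. Let $\mathcal M\subset\CC\times\CC^N$ be an irreducible closed set dominating the first factor, which has coordinate $\eps$. If $(0,0)\in\mathcal M$, then the fibre over $\eps=0$ has dimension $\dim\mathcal M-1$. We call this fibre the \emph{limit} of $\mathcal M$.

\subsection{Degenerations and a trivial bound}
Let $S\subset\ZZ^r$ be finite and let $\varphi:S\to\ZZ$ be a function. A \emph{face} of $\varphi$ is the set of points of $S$ at which $\varphi-l$ is minimal, for some linear form $l$ with rational coefficients.

\begin{lemma}\label{lem:faces}
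The dimension of $Z[S]$ is at most that of
\[
\{(x_u)_{u\in S}:\ (x_u)_{u\in\tau}\in Z[\tau]\text{ for every face }\tau\text{ of }\varphi\}.
\]
\end{lemma}

\begin{proof}
After multiplying $\varphi$ by a positive integer, each of the finitely many faces is defined by a form $l$ with integer coefficients $l_1,\ldots,l_r$. Let $M$ be an irreducible component of $Z[S]$, and let $\mathcal M$ be the closure of
\[
\{(\eps,x):\ \eps\neq0,\ (\eps^{\varphi(u)}x_u)_u\in M\}.
\]
Since $0\in M$, we have $(0,0)\in\mathcal M$, and the limit has dimension $\dim M$.

Let $\tau$ be the face defined by $l$, and let $c$ be the minimum of $\varphi-l$. Substituting $\eps^{-l_i}t_i$ for $t_i$ and scaling by $\eps^{-c}$ gives
\[
\sum_{u\in S}\eps^{\varphi(u)-l(u)-c}x_ut^u\in Z
\]
for all $(\eps,x)\in\mathcal M$ with $\eps\neq0$. The exponents of $\eps$ are non-negative, so this closed condition holds on all of $\mathcal M$. At $\eps=0$ it says that $(x_u)_{u\in\tau}\in Z[\tau]$.
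\end{proof}

\begin{corollary}\label{cor:cut}
If $S=S'\sqcup S''$, where $S'$ and $S''$ are strictly separated by a hyperplane, then
\[
\dim Z[S]\leq\dim Z[S']+\dim Z[S''].
\]
Consequently $\dim Z[S]\leq|S|\dim Z$ for every $S$.
\end{corollary}

\begin{proof}
We may assume both parts are non-empty. Choose an affine function $a$ with integer coefficients which is negative on $S'$ and positive on $S''$. Then $S'$ and $S''$ are faces of $\max\{0,a\}$. For the last statement, cut $S$ repeatedly until only points remain.
\end{proof}

\subsection{Specialization}
The uniformity of our bounds comes from a reduction to varieties over $\CC$. In this subsection, $K=\CC(T)$ is the function field of any smooth irreducible variety $T$ of dimension $r$.

Let $X\subset\PP^n_K$ have dimension $m$, and choose generators of its homogeneous ideal. Over a dense open set $U\subset T$ their coefficients are regular, and they define a closed family of fibres $X_p\subset\PP^n_\CC$. By constructibility we may shrink $U$ so that for all $p\in U$:
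\begin{itemize}
\item $\dim X_p=m$ and $\ell(X_p)=\ell(X)$;
\item if $X$ is geometrically integral, then $X_p$ is integral of the same degree;
\item for a given $e$, if $X_{\overline K}$ has no rational curve of degree less than $e$, then neither has $X_p$.
\end{itemize}

\begin{lemma}\label{lem:special}
Let $p\in U$, let $t_1,\ldots,t_r$ be local parameters at $p$, and let $Z$ be the cone over $X_p$. Let $V\subset\cO_{T,p}$ be a finite-dimensional subspace, and let $S$ be the set of lexicographically smallest exponents in the Taylor series of its non-zero elements. Then
\[
\dim\widehat X(V)\leq\dim Z[S].
\]
In particular, for $K=\CC(t_1,\ldots,t_r)$ we have $\dim\widehat X(V_b)\leq\dim Z[S_b]$.
\end{lemma}

\begin{proof}
The space $V$ has a basis $(g_u)_{u\in S}$ in which $g_u$ is $t^u$ plus lexicographically larger terms. Take an integer $R>\max_{u\in S}|u|$ and put $w=(R^{r-1},\ldots,R,1)$. If $u\in S$ and $u'\in\ZZ^r_{\geq0}$ is lexicographically larger, then $w\cdot u'>w\cdot u$. Writing $\eps^wt=(\eps^{w_i}t_i)_i$, it follows that
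\[
g_{u,\eps}(t)=\eps^{-w\cdot u}g_u(\eps^wt)
\]
lies in $\CC[\eps][[t]]$ and equals $t^u$ at $\eps=0$.

Let $M$ be an irreducible component of $\widehat X(V)$. Let $\mathcal M$ be the closure of the set of $(\eps,(\eps^{w\cdot u}a_u)_u)$ with $\eps\neq0$ and $\sum a_ug_u\in M$. For each of the chosen equations $F(t;\cdot)$ of $X$, the identity
\[
F\Bigl(\eps^wt;\sum_ux_ug_{u,\eps}(t)\Bigr)=0
\]
holds for $(\eps,x)$ in this set. The coefficient of each power of $t$ is a polynomial in $(\eps,x)$, so the identity holds on $\mathcal M$. Thus the limit of $\mathcal M$, which has dimension $\dim M$, lies in $Z[S]$.

For the last statement, translate the variables so that $p$ is the origin. This preserves $V_b$.
\end{proof}

\subsection{Linear spaces}
We use two classical results from complex projective geometry. The first is that the general fibre of the Gauss map is linear \cite[Chapter I, Theorem 2.3]{Zak}: if $J$ is an irreducible cone and $z\in J$ is general, then the closure of $\{y\in J_{\mathrm{sm}}:T_yJ=T_zJ\}$ is a vector subspace. Combined with the argument of Terracini's lemma, it gives the following.

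\begin{lemma}\label{lem:join}
Let $Z$ be a cone, and let $A,B\subset Z$ be irreducible closed subsets such that $\CC a+\CC a'\subset Z$ for all $a\in A$ and $a'\in B$. Then
\[
\lambda(Z)\geq\dim A+\dim B-\dim Z.
\]
\end{lemma}

\begin{proof}
We may replace $A$ and $B$ by the cones they generate. Let $J\subset Z$ be the closure of $A+B$. By generic smoothness, there is a dense open set $W\subset A_{\mathrm{sm}}\times B_{\mathrm{sm}}$ on which $T_aA+T_{a'}B$ has dimension $\dim J$. Take a general $z\in J$, and let $\Lambda\subset J$ be the closure of the fibre of the Gauss map through $z$. The set
\[
W_z=\{(a,a')\in W:a+a'=z\}
\]
has dimension $\dim A+\dim B-\dim J$.

Let $(a,a')\in W_z$. Tangent spaces of a cone are invariant under scaling. So if $\alpha\alpha'\neq0$ and $y=\alpha a+\alpha'a'$ is a smooth point of $J$, then $T_yJ=T_aA+T_{a'}B$. This applies to $(\alpha,\alpha')=(1,1)$, and hence to a dense set of pairs $(\alpha,\alpha')$. Therefore $\CC a+\CC a'\subset\Lambda$. The map $(a,a')\mapsto a$ is thus an injection of $W_z$ into the vector space $\Lambda$.
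\end{proof}

The second result classifies the varieties with the most lines.

\begin{theorem}[B.~Segre \cite{Seg}, see also \cite{Rog}]\label{thm:Segre}
Let $Y\subset\PP^n_\CC$ be irreducible of dimension $m\geq2$. If the variety of lines on $Y$ has dimension at least $2m-3$, then $Y$ has degree $2$ or contains a linear space of dimension $m-1$.
\end{theorem}

\subsection{Examples}
All varieties in this subsection are defined over $\CC$.

\begin{example}\label{ex:linear}
For $k\geq1$ we have $\dim\PP^k(b)=(k+1)N_b-1$. So a variety $X$ containing a line has exponent at least $\ell(X)+1$. If $X$ is the $e$-th Veronese image of $\PP^m$, then $X(b)$ is identified with $\PP^m(\lceil b/e\rceil)$, and equality holds in Theorem~\ref{thm:D}.
\end{example}

\begin{example}\label{ex:quadric}
Let $X\subset\PP^{m+1}$ be a smooth quadric with $m\geq2$. Then $s(X)=\lceil m/2\rceil$. The cone $\widehat X(V_b)$ is defined by $N_{2b-1}$ equations in $(m+2)N_b$ unknowns, so each of its components has dimension at least $(m+2)N_b-N_{2b-1}$. It contains a coprime tuple of degree $b-1$, namely $a+t_1^{b-1}a'$, where $a,a'$ span a line of $X$. Hence
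\[
\dim X(b)\geq(m+2)N_b-N_{2b-1}-1.
\]
For $m\geq2^{r+3}$ this gives equality in Theorem~\ref{thm:A}. For $m=2s$ we have $s(X)=s$, and together with Example~\ref{ex:linear} we find that the exponent is at least $m+1-\min\{s,2^r-1\}$.
\end{example}

\begin{example}\label{ex:pencil}
Let $m\geq2^{r+3}$, and let $X\subset\PP^1\times\PP^m$ be a general divisor of bidegree $(1,2)$, in the Segre embedding. It is integral of degree $2m+1$. Its fibres over $\PP^1$ are quadrics of corank at most one, and every linear space of dimension at least $2$ lies in a fibre. So $s(X)\geq m/2$. Applying Example~\ref{ex:quadric} to the one-parameter family of smooth fibres gives $\dim X(b)\geq(m+1)N_b-N_{2b-1}$, which is equality in Theorem~\ref{thm:B}.
\end{example}

\section{Configurations of lines}\label{sec:graphs}

In this section $Z$ is a cone of dimension $D$. For $a\in Z$ put
\[
C(a)=\{y\in Z:\CC a+\CC y\subset Z\}.
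\]
For a finite simple graph $G$ with vertex set $V(G)$ and edge set $E(G)$, define
\[
Z^G=\{(x_v)\in Z^{V(G)}:\ x_v\in C(x_u)\text{ for every edge }uv\}.
\]

\subsection{The graph of exponents}
For $u\in\RR^r$ put $z_i(u)=u_i+\ldots+u_r$. The map $z=(z_1,\ldots,z_r)$ restricts to an automorphism of $\ZZ^r$. Call distinct $u,v\in\ZZ^r$ \emph{adjacent} if $z(v-u)$ or $z(u-v)$ lies in $\{0,1\}^r$. Let $G(S)$ be the resulting graph on a finite set $S\subset\ZZ^r$. Its vertices have degree at most $2^{r+1}-2$.

\begin{lemma}\label{lem:graph}
For every finite $S\subset\ZZ^r$ we have $\dim Z[S]\leq\dim Z^{G(S)}$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:faces} to the positive definite quadratic form
\[
\varphi=\sum_iz_i^2+\sum_{i<j}(z_i-z_j)^2 .
\]
For $c\in\QQ^r$, the function $y\mapsto\varphi(y-c)$ differs from $\varphi$ by an affine function. So the points of $S$ where it is minimal form a face. Taking $c\in S$ shows that every point is a face.

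Now let $uv$ be an edge. Put $c=(u+v)/2$, and let $I$ be the set of $i$ with $z_i(u)\neq z_i(v)$. For $y\in\ZZ^r$, the number $z_i(y-c)$ lies in $\frac12+\ZZ$ if $i\in I$ and in $\ZZ$ otherwise. Each square in $\varphi(y-c)$ is therefore at least $1/4$ or at least $0$, according to a rule which depends only on $I$. All these bounds are attained exactly when $z_i(y-c)=0$ for $i\notin I$ and the $z_i(y-c)$ with $i\in I$ have a common value $\pm\frac12$. This means that $y\in\{u,v\}$. So $\{u,v\}$ is a face.

Finally $Z[\{u,v\}]=\{(a,y):y\in C(a)\}$, because $t^{v-u}$ takes every non-zero value.
\end{proof}

\begin{lemma}\label{lem:count}
The graph $G(S_b)$ has $N_{2b-1}-N_b$ edges, and it has a path through all its vertices.
\end{lemma}

\begin{proof}
We have $z(S_b)=\{b-1\geq z_1\geq\ldots\geq z_r\geq0\}\cap\ZZ^r$. The map $\{u,v\}\mapsto u+v$ is a bijection from the pairs of equal or adjacent points of $S_b$ onto $S_{2b-1}$. Its inverse halves the coordinates $z_i$ and rounds them all down, respectively all up. This gives the number of edges.

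For the path we recall the Gray code of \cite{Kli}. The $q$-tuples of non-negative integers with sum $k$ can be listed from $(k,0,\ldots,0)$ to $(0,\ldots,0,k)$ so that each step moves one unit from one entry to another. Indeed, let the last entry take the values $0,1,\ldots,k$ in turn, and run through the lists for the first $q-1$ entries alternately forwards and backwards. Taking $q=r+1$ and $k=b-1$ lists $S_b$ with steps of the form $\pm\mathbf e_i$ or $\mathbf e_i-\mathbf e_j$. All such steps are edges.
\end{proof}

\subsection{Moving one vertex}
Let $G$ be a finite simple graph and let $M$ be an irreducible component of $Z^G$. For $x\in M$ and a vertex $v$, let $M_v(x)\subset Z$ be the set of $y$ for which replacing $x_v$ by $y$ gives a point of $M$. This is a fibre of the projection which forgets $x_v$. Let $f_v$ be its dimension for general $x$. Every irreducible component of every $M_v(x)$ has dimension at least $f_v$.

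Let $Y_v$ and $Y_{uv}$ be the closures of the images of $M$ under $x\mapsto x_v$ and $x\mapsto(x_u,x_v)$. We write $d(v)$ for the degree of $v$.

\begin{lemma}\label{lem:move}
Suppose that for some $k$ we have $\lambda(Z)<D-2k$, and $f_u\geq D-k$ for every vertex $u$. Then for every vertex $v$:
\begin{enumerate}
\item $f_v\leq\dim Y_v-d(v)$;
\item $f_v\leq\dim Y_{uv}-\dim Y_u-(d(v)-1)$ for every neighbour $u$ of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_1,\ldots,u_d$ be the neighbours of $v$. For (1), put
\[
B_0(x)=Y_v,\qquad B_j(x)=B_{j-1}(x)\cap C(x_{u_j})\quad(1\leq j\leq d).
\]
All these sets contain $M_v(x)$. Choose a dense open set $M^\circ\subset M$ on which their dimensions are constant. It suffices to show that on $M^\circ$ the dimension drops at every step.

Suppose it does not drop at step $j$. Fix $x\in M^\circ$, and let $A$ be an irreducible component of $M_{u_j}(x)$ containing $x_{u_j}$. For $a$ in a dense open subset of $A$, replacing $x_{u_j}$ by $a$ gives another point of $M^\circ$. The replacement does not change $B_{j-1}(x)$, which depends only on $x_{u_1},\ldots,x_{u_{j-1}}$. Hence $C(a)$ contains an irreducible component of $B_{j-1}(x)$ of maximal dimension.

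There are finitely many such components, and containing a given one is a closed condition on $a$. So one of them, say $B$, lies in $C(a)$ for all $a\in A$. We have $\dim A\geq f_{u_j}\geq D-k$ and $\dim B\geq f_v\geq D-k$. Lemma~\ref{lem:join} now gives $\lambda(Z)\geq D-2k$, a contradiction.

For (2), take $u_1=u$ and start instead from $B_1(x)=\{y:(x_u,y)\in Y_{uv}\}$. This set contains $M_v(x)$, depends only on $x_{u_1}$, and has dimension $\dim Y_{uv}-\dim Y_u$ for general $x$. The same argument applies to the steps $j=2,\ldots,d$.
\end{proof}

The following estimate is the main ingredient of Theorems~\ref{thm:A} and~\ref{thm:B}.

\begin{proposition}\label{prop:graph}
Let $G$ be a graph whose vertices have degree at most $\Delta$, and let $P\subset E(G)$ be the set of edges of a possibly empty union of vertex-disjoint paths. Assume that $\lambda(Z)<D-2\Delta-2$. If $P\neq\varnothing$, assume also that $Z$ is the cone over an irreducible projective variety of degree at least $3$. Then
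\[
\dim Z^G\leq D\,|V(G)|-|E(G)|-|P|.
\]
\end{proposition}

\begin{proof}
We use induction on the number of vertices, the empty graph being trivial. Let $M$ be an irreducible component of $Z^G$, and let $h(v)\leq2$ be the number of edges of $P$ at $v$. Forgetting $x_v$ maps $M$ into $Z^{G-v}$. So the induction hypothesis gives the result as soon as $f_v\leq D-d(v)-h(v)$ for one vertex $v$. We assume that
\begin{equation}\label{eq:free}
f_v\geq D-d(v)-h(v)+1\qquad\text{for all }v,
\end{equation}
and derive a contradiction.

By \eqref{eq:free}, Lemma~\ref{lem:move} applies with $k=\Delta+1$. Its first part gives
\[
0\leq D-\dim Y_v\leq h(v)-1\qquad\text{for all }v.
\]
This is already impossible if $P=\varnothing$. Otherwise $Z$ is irreducible, and every $Y_v$ has codimension at most one in $Z$.

Let $v$ be an end of one of the paths, so that $h(v)=1$, and let $u$ be a neighbour of $v$. Then $Y_v=Z$ and $f_v\geq D-d(v)$. The second part of Lemma~\ref{lem:move} gives $\dim Y_{uv}\geq\dim Y_u+D-1$. Projecting $Y_{uv}$ to $Y_v=Z$, we get
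\[
\dim(Y_u\cap C(y))\geq\dim Y_u-1\qquad\text{for general }y\in Z.
\]
We claim that $\dim C(y)\geq D-1$ for general $y$. This is clear if $Y_u=Z$. Otherwise $\dim Y_u=D-1$ and $y\notin Y_u$. Every irreducible component of $C(y)$ is a cone stable under translation by $\CC y$. It therefore contains $y$, and so does not lie in $Y_u$. Hence $\dim C(y)>\dim(Y_u\cap C(y))\geq D-2$, as claimed.

Put $m=D-1$. By the claim, the lines through a general point of $\PP(Z)$ form a family of dimension at least $m-2$. So the variety of lines on $\PP(Z)$ has dimension at least $2m-3$. Since $\PP(Z)$ has degree at least $3$ and $\lambda(Z)<D-1$, this contradicts Theorem~\ref{thm:Segre}.
\end{proof}

If only the edges of a path are used, it is enough that $Z$ is not linear.

\begin{lemma}\label{lem:path}
Let $Z$ be an irreducible cone which is not a vector space, and let $G$ be a path with $N$ vertices. Then $\dim Z^G\leq(D-1)N+1$.
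\end{lemma}

\begin{proof}
The set $\Lambda=\{a\in Z:C(a)=Z\}$ is a vector space with $Z+\Lambda=Z$. As $Z$ is irreducible and not linear, $\dim\Lambda\leq D-2$. Number the vertices along the path, and let $M$ be an irreducible component of $Z^G$. Call $i$ \emph{special} if $x_i\in\Lambda$ for all $x\in M$.

Let $\delta_i$ be the difference between the dimensions of the projections of $M$ to the first $i$ and to the first $i-1$ vertices. Then $\delta_i\leq D$ for all $i$, and $\delta_i\leq D-2$ if $i$ is special. If $i>1$ and $i-1$ is not special, then $\delta_i\leq D-1$. So every $i>1$ with $\delta_i=D$ has $\delta_{i-1}\leq D-2$, and summing gives the bound.
\end{proof}

\section{Tangent sections}\label{sec:tangent}

In this section we prove Theorem~\ref{thm:C} for cones over $\CC$.

\subsection{Fixing the terms of low degree}

\begin{lemma}\label{lem:gap}
Let $Z$ be a cone of dimension at most $D$, let $b\geq2$, and put $j=\lceil b/2\rceil$. Then either $\dim Z[S_b]\leq\lambda(Z)N_b$, or there is a cone $Z'\subset Z$ of dimension at most $D-1$ with
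\[
\dim Z[S_b]\leq DN_j+D+\dim Z'[S_b\setminus S_j].
\]
\end{lemma}

\begin{proof}
Let $M$ be a component of $Z[S_b]$ of maximal dimension, and view its points as polynomial maps $x:\CC^r\to Z$. Let $Y$ be the closure of $\{x(0):x\in M\}$, which is an irreducible cone. The connected group of translations of $\CC^r$ preserves $M$. Hence every $x\in M$ takes all its values in $Y$. If $Y$ is a vector space, then the first alternative holds. Assume that it is not.

Put $\fm=(t_1,\ldots,t_r)$. The $\CC[t]/\fm^j$-points of the smooth locus of $Y$ form a variety of dimension $N_j\dim Y$, and reduction modulo $\fm^j$ maps a dense open subset of $M$ into it. So some fibre has an irreducible component $\Phi$ with
\[
\dim\Phi\geq\dim M-DN_j.
\]
The points of $\Phi$ have the form $x'+y$, where $x'$ is a fixed polynomial map of degree less than $j$, the point $a=x'(0)$ is smooth on $Y$, and $y$ has exponents in $S_b\setminus S_j$.

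Let $\mathcal M$ be the closure of the set of $(\eps,y(\eps t))$ with $\eps\neq0$ and $x'+y\in\Phi$. It contains $(0,0)$ because $j\geq1$. Every $(\eps,\tilde y)\in\mathcal M$ satisfies $x'(\eps t)+\tilde y(t)\in Y$ for all $t$. So the limit of $\mathcal M$ has dimension $\dim\Phi$, and it consists of maps $y$ with exponents in $S_b\setminus S_j$ such that $a+y(t)\in Y$.

For such a $y$ and any $F$ in the ideal of $Y$, Taylor expansion gives
\[
0=F(a+y)\equiv dF_a(y)\pmod{\fm^{2j}}.
\]
But $dF_a(y)$ has degree less than $b\leq2j$, so it vanishes. Thus $a+y$ takes values in $Z'=Y\cap T_aY$, where $T_aY$ is viewed as a vector subspace containing $a$. Since $a$ is smooth and $Y$ is irreducible and not linear, $\dim Z'<\dim Y$. By Corollary~\ref{cor:cut},
\[
\dim\Phi\leq\dim Z'[\{0\}\cup(S_b\setminus S_j)]\leq D+\dim Z'[S_b\setminus S_j].\qedhere
\]
\end{proof}

\subsection{Iteration}
Fix an integer $L\geq1$. For $D\geq L$ and finite $S\subset\ZZ^r$, let $g_D(S)$ be the maximum of $\dim Z[S]$ over all cones $Z$, in any vector space, with $\dim Z\leq D$ and $\lambda(Z)\leq L$. The function $g_D$ is monotone and translation invariant. By Corollary~\ref{cor:cut} it is at most $D|S|$, and it is subadditive under cuts by hyperplanes. Put $Q_k=\{0,\ldots,k-1\}^r$ and
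\[
\theta_D=\inf_{k\geq1}g_D(Q_k)/k^r .
\]
To iterate Lemma~\ref{lem:gap}, we need to compare different shapes of $S$.

\begin{lemma}\label{lem:shape}
For a compact convex set $\Omega\subset\RR^r$ we have
\[
g_D(b\Omega\cap\ZZ^r)\leq(\theta_D\vol\Omega+o(1))b^r .
\]
Moreover $g_D(S_b)=(\theta_D+o(1))N_b$.
\end{lemma}

\begin{proof}
Fix $k$, and cut $b\Omega\cap\ZZ^r$ along the hyperplanes $u_i=ka-\frac12$ with $a\in\ZZ$. This produces at most $(\vol\Omega+o(1))(b/k)^r$ non-empty pieces, each contained in a translate of $Q_k$. The first statement follows by taking the infimum over $k$. It includes the upper bound for $S_b$.

For the lower bound, the hyperplane $|u|=b-\frac12$ cuts $Q_b$ into $S_b$ and a subset of $b\Omega'$, where $\Omega'=\{u\in[0,1]^r:|u|\geq1\}$. Hence
\[
\theta_Db^r\leq g_D(Q_b)\leq g_D(S_b)+\bigl(\theta_D(1-1/r!)+o(1)\bigr)b^r.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:theta}
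For $s\geq0$ we have $\theta_{L+s}\leq L+s-\gamma_r(s)$.
\end{proposition}

\begin{proof}
For $s=0$ this is the trivial bound. Let $s\geq1$ and $D=L+s$. By Lemma~\ref{lem:gap}, with $j=\lceil b/2\rceil$,
\[
g_D(S_b)\leq\max\{LN_b,\ DN_j+D+g_{D-1}(S_b\setminus S_j)\}.
\]
The set $S_b\setminus S_j$ lies in $b\Omega$, where $\Omega=\{u\in\RR^r_{\geq0}:\frac12\leq|u|\leq1\}$ is convex of volume $(1-2^{-r})/r!$. Dividing by $N_b$ and using Lemma~\ref{lem:shape}, we obtain
\[
\theta_D\leq\max\{L,\ 2^{-r}D+(1-2^{-r})\theta_{D-1}\}.
\]
By induction, the second term is at most
\[
D-(1-2^{-r})(1+\gamma_r(s-1))=D-\gamma_r(s).
\]
So is the first term, since $\gamma_r(s)\leq s$.
\end{proof}

\section{Geometric dimension growth}\label{sec:main}

\subsection{Breaking along lines}
Let $X\subset\PP^n_K$ and $e$ be as in Theorem~\ref{thm:D}, and let $U\subset\AA^r\subset\PP^r$ be as in Section~\ref{sec:prelim}. We identify polynomials of degree at most $\delta$ with forms of degree $\delta$ on $\PP^r$. In the following version of bend-and-break we fix values in the cone over $X$. This forces all the rational curves to split off in the same fibre.

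\begin{lemma}\label{lem:break}
Let $\Gamma\subset\widehat X(V_{\delta+1})$ be an irreducible curve, and let $R\subset\PP^r$ be a line on which some member of $\Gamma$ has no base point. Suppose that there are distinct points $p_1,\ldots,p_j\in R\cap U$ such that each vector $x(p_i)\in\CC^{n+1}$ is independent of $x\in\Gamma$. If $je>\delta$, then $x|_R$ is independent of $x\in\Gamma$.
\end{lemma}

\begin{proof}
Suppose not. Then some coefficient of $x|_R$ is a non-constant function on $\Gamma$, so it has a pole at a point $0$ of the smooth projective model of $\Gamma$. Let $\eps$ be a parameter at $0$, and let $a>0$ be the largest pole order at $0$ among the coefficients.

For a small Zariski neighbourhood $C$ of $0$, the tuple $\eps^ax|_R$ defines a linear system on the smooth surface $R\times C$. It has no horizontal fixed component, because the general member of $\Gamma$ has no base point on $R$. By the choice of $a$, it has no vertical fixed component either. It vanishes at each $(p_i,0)$, since $x(p_i)$ is constant. So these $j$ points are points of indeterminacy of the associated map $R\times C\dashrightarrow\PP^n$.

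Resolve the map by blowing up points. Over each $(p_i,0)$, some exceptional curve is not contracted. Its image is a rational curve in $X_{p_i}$, so the pullback of $\cO(1)$ has degree at least $e$ on it. This pullback has non-negative degree on every component of the fibre over $0$, and total degree $\delta$ on that fibre. Hence $je\leq\delta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Put $j=\lceil b/e\rceil$ and fix $\delta<b$, so that $je>\delta$. Let $M$ be an irreducible component of the open subset of $\widehat X(V_{\delta+1})$ consisting of coprime tuples of degree $\delta$. We must show that $\dim M\leq(m+1)N_j$.

Fix $x\in M$. Its base locus has codimension at least $2$ in $\PP^r$. Choose $j+r-1$ general hyperplanes in $\PP^r$, and call the intersection of $r-k$ of them a \emph{$k$-flat}. The base locus of $x$ meets each flat in codimension at least $2$. There are $\binom{j+r-1}{r}=N_j$ flats of dimension $0$, and they lie in $U$. (They form an interpolation set in the sense of Chung--Yao \cite{CY}.) Evaluation at these points maps $M$ to a product of $N_j$ cones of dimension $m+1$. It is enough to show that $x$ is isolated in its fibre.

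Suppose that the fibre contains an irreducible curve $\Gamma$ through $x$. We show by induction on $k$ that all members of $\Gamma$ have the same restriction to each $k$-flat. This holds for $k=0$. A $k$-flat $\Pi$ with $k\geq1$ contains $j+k-1\geq j$ flats of dimension $k-1$, each of which meets $U$. A general line $R\subset\Pi$ misses the base locus of $x$, and meets these flats in distinct points of $U$. By Lemma~\ref{lem:break}, the members of $\Gamma$ agree on $R$. They therefore agree on $\Pi$.

For $k=r$ we find that $\Gamma$ is a point, which is absurd.
\end{proof}

\subsection{Proofs of main results}
For $X\subset\PP^n_K$ of dimension $m$, let $Z$ be the cone given by Lemma~\ref{lem:special}. It has dimension $D=m+1$, and $\lambda(Z)=D-s(X)$. We may assume that $X(b)$ is non-empty. By \eqref{eq:cone} and Lemma~\ref{lem:graph},
\begin{equation}\label{eq:chain}
\dim X(b)+1\leq\dim Z[S_b]\leq\dim Z^{G(S_b)} .
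\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Put $\Delta=2^{r+1}-2$. Then $s(X)\geq2\Delta+4$, so Proposition~\ref{prop:graph} applies to $G(S_b)$. Taking $P=\varnothing$ and using Lemma~\ref{lem:count}, we get
\[
\dim Z^{G(S_b)}\leq(m+1)N_b-(N_{2b-1}-N_b).
\]
Together with \eqref{eq:chain}, this proves Theorem~\ref{thm:A}.

Under the hypotheses of Theorem~\ref{thm:B}, the cone $Z$ is irreducible of degree at least $3$. We may then take for $P$ the $N_b-1$ edges of the path from Lemma~\ref{lem:count}. This lowers the bound by $N_b-1$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $L=\ell(X)+1$ in Section~\ref{sec:tangent}. Then $\dim X(b)\leq g_{m+1}(S_b)$ by \eqref{eq:chain}, and we conclude by Lemma~\ref{lem:shape} and Proposition~\ref{prop:theta}. The function $g_{m+1}$ depends only on $m$, $r$ and $L\leq m+1$, which gives the uniformity of the error term.
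\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Choose $p\in U$ outside the support of $H$, together with local parameters at $p$, and let $Z$ be the cone over $X_p$. Taking lexicographically smallest exponents is the valuation attached to a flag at $p$. Let $\Omega\subset\RR^r$ be the corresponding Okounkov body of $H$. It is compact and convex, and $b\Omega$ contains the valuations of the non-zero elements of $W_b$. By \cite[Theorem A]{LM}, we have $\dim W_b\sim b^r\vol\Omega$ and $\vol\Omega>0$.

Put $S=b\Omega\cap\ZZ^r$, so that $|S|\sim\dim W_b$. By Lemma~\ref{lem:special}, it suffices to prove that $\dim Z[S]\leq(\theta+o(1))|S|$. In the case of Theorem~\ref{thm:C}, this follows from Lemma~\ref{lem:shape} and Proposition~\ref{prop:theta}.

For the other two cases, note that all but $O(b^{r-1})$ vertices of $G(S)$ have degree $2^{r+1}-2$. So $G(S)$ has $(2^r-1+o(1))|S|$ edges. The edges of the form $\{u,u+\mathbf e_1\}$ make up vertex-disjoint paths, and there are $(1+o(1))|S|$ of them. Now apply Lemma~\ref{lem:graph} and Proposition~\ref{prop:graph}, with $P$ empty or equal to this set of edges.
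\end{proof}

The same degeneration also gives the bound $\dim X(b)\leq mb$ of \cite{BHV} for geometrically integral varieties, in any number of variables.

\begin{proposition}\label{prop:nonlinear}
Let $X\subset\PP^n_K$ be geometrically integral, of dimension $m$ and degree at least $2$. Then $\dim X(b)\leq mN_b$ for every $b\geq1$.
\end{proposition}

\begin{proof}
In \eqref{eq:chain}, keep only the edges of the path from Lemma~\ref{lem:count}, and apply Lemma~\ref{lem:path}.
\end{proof}

We end with the arithmetic consequence. For $X\subset\PP^n$ over $\QQ(t_1,\ldots,t_r)$, let $N(X;b,h)$ count the points of $X$ with coprime coordinates in $\ZZ[t_1,\ldots,t_r]$ of degree less than $b$ and with coefficients in $[-h,h]$. There are $B=(2h+1)^{N_b}$ choices for each coordinate.

\begin{corollary}\label{cor:arith}
Let $X\subset\PP^n$ be geometrically integral of dimension $m$ and degree $d$ over $\QQ(t_1,\ldots,t_r)$. Suppose that $X$ satisfies the hypotheses of one of Theorems~\ref{thm:A}--\ref{thm:D}, and let $\theta$ be respectively
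\[
m+2-2^r,\qquad m+1-2^r,\qquad m+1-\gamma_r(s(X)),\qquad (m+1)/e^r.
\]
Then for every $\eps>0$ we have $N(X;b,h)\leq B^{\theta+\eps}$, as soon as the integers $b$ and $h$ are large enough in terms of $n,d,r$ and $\eps$.
\end{corollary}

\begin{proof}
The variety $X$ is cut out set-theoretically by forms of degree at most $d$. So for $\delta<b$, the set $\widehat X(V_{\delta+1})$ is defined by equations of degree at most $d$ in at most $(n+1)N_b$ unknowns. By B\'ezout's inequality, the degrees of its irreducible components sum to at most $d^{(n+1)N_b}$. A component containing a coprime tuple of degree $\delta$ has dimension at most $\dim X(b)+1$.

By the Schwartz--Zippel bound, an irreducible affine variety of degree $d'$ and dimension $k$ has at most $d'(2h+1)^k$ integral points with coordinates in $[-h,h]$. Summing over the components and over $\delta$ gives
\[
N(X;b,h)\leq b\,d^{(n+1)N_b}(2h+1)^{\dim X(b)+1},
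\]
and the result follows from the main theorems.
\end{proof}

Unlike the geometric bounds, these arithmetic exponents are not claimed to be optimal.

\end{document}
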